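\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\sfi}{\mathsf{i}}
\newcommand{\sfj}{\mathsf{j}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sfw}{\mathsf{w}}
\newcommand{\bal}{\mathrm{bal}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Hg}{\overline{H}{}^1}
\DeclareMathOperator{\Fitt}{Fitt}
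\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollaryx}[theoremx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title{Bounding Selmer groups for the triple product of Coleman families}
\author{Claude}
\date{Autonomous unpublished manuscript}

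\begin{document}

\begin{abstract}
Consider three Coleman families, of arbitrary slopes, passing through newforms whose triple product is self-dual. We show that the square of the unbalanced triple product $p$-adic $L$-function lies in the Fitting ideal of the corresponding Selmer sheaf, in all three variables. This gives the Bloch--Kato conjecture in analytic rank zero for unbalanced triple products at non-ordinary primes, under mild hypotheses. No Euler system is known in this setting. Instead we deform the diagonal class in auxiliary tame directions, along which the Selmer complex is given to first order by a generic alternating matrix.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{DR22} and \cite{BSV}, Darmon--Rotger and Bertolini--Seveso--Venerucci interpolate the \'etale classes of diagonal cycles along three Hida families. As explained by Huang \cite{Huang}, the second construction also applies to Coleman families $\cF_1,\cF_2,\cF_3$. It produces \emph{diagonal classes}
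\[
\kappa\in H^1(\QQ,\bV),
\]
where $\bV$ is the self-dual twist of the tensor product of the three families of Galois representations. An explicit reciprocity law recovers from these classes the $p$-adic $L$-functions of Andreatta--Iovita \cite{AI}.

On the algebraic side, Pottharst \cite{Pot} attaches to such a family coherent sheaves whose fibres at classical points are dual to Bloch--Kato Selmer groups. For the convolution of \emph{two} Coleman families, Graham, Gulotta and Xu \cite{GGX} conjectured that the Fitting ideal of the Selmer sheaf contains the $p$-adic $L$-function. They proved an inclusion of supports when one weight is fixed and classical, and Loeffler--Zerbes \cite{LZ25} later proved a divisibility in the cyclotomic variable. Both results rest on the Beilinson--Flach Euler system. For a triple product, twisting by Dirichlet characters destroys the self-duality on which $\kappa$ depends, and no Euler system is known in the absence of complex multiplication. One is led to ask:
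\begin{itemize}
\item Does the single class $\kappa$ bound the Selmer sheaves of $\bV$?
\end{itemize}
We show that it does, in the strong form predicted in \cite{GGX} for two families.

\subsection{Summary of results}\label{Summary}

Fix a prime $p\geq5$ and an integer $N$ prime to $p$. For $i=1,2,3$ let $f_i$ be a cuspidal newform of level $N_i\mid N$, character $\varepsilon_i$ and weight $k_i=r_i+2\geq1$. Suppose that $\varepsilon_1\varepsilon_2\varepsilon_3=1$, so that $r=(r_1+r_2+r_3)/2$ is an integer. Let $M_i$ be the cohomological Galois representation of $f_i$ over a large $p$-adic field $E$, and put
\[
V=M_1\otimes M_2\otimes M_3(r+2)\cong V^*(1).
\]
Our hypotheses are the following (see Appendix \ref{App}).
\begin{enumerate}
\item Each $f_i$ has a noble $p$-stabilisation (Definition \ref{Noble}), which we fix. If $k_i\geq2$, this only asks that the Hecke polynomial at $p$ have distinct roots.
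\item $V$ is absolutely irreducible.
\item For at least one $i$, we have $k_i\geq2$ and the residual representation of $f_i$ is irreducible.
\end{enumerate}

Let $\cF_i$ be the Coleman family through the chosen stabilisation, over a small closed disc $X_i$ about $r_i$ in weight space. Put $X=X_1\times X_2\times X_3$ and $\bx_0=(r_1,r_2,r_3)$. There are four Selmer sheaves on $X$. The sheaf $\cS_i$ interpolates the dual Bloch--Kato Selmer groups in the range where the $i$-th form has weight at least the sum of the other two, and $\cS_\bal$ does so in the remaining, \emph{balanced}, range. Let $L_p^{(i)}\in\OO(X)$ be the $p$-adic $L$-function which interpolates square roots of central values in the $i$-th range. It depends on a choice of test vectors. The main conjecture takes the following form.

\begin{conjecture*}
If all the finite local root numbers of $V$ are $+1$, then $\Fitt_0(\cS_i)$ is generated by the elements $(L_p^{(i)})^2$, as the test vectors vary.
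\end{conjecture*}

For a diagonal class $\kappa$, let $\ind(\kappa)\subset\OO(X)$ be the ideal of its zero scheme (\S\ref{SheafDef}). Let $\cL_i(\kappa)\in\OO(X)$ be the coordinate of its localisation at $p$ which appears in the $i$-th reciprocity law (\S\ref{LSection}).

\begin{theoremx}\label{ThmA}
Assume (1)--(3), and let $\kappa$ be a diagonal class. If $X$ is small enough, there is an element $u\in\OO(X)$ such that
\[
\ind(\kappa)^2=u\cdot\Fitt_1(\cS_\bal),\qquad \big(\cL_i(\kappa)^2\big)=u\cdot\Fitt_0(\cS_i)\quad(i=1,2,3).
\]
If $\kappa$ does not vanish at $\bx_0$, then $u$ can be taken to be a unit. Moreover, for each $i$ and each choice of test vectors, we have
\[
(L_p^{(i)})^2\in\Fitt_0(\cS_i)
\]
once $X$ is small enough. In particular $\cS_i$ is torsion if $L_p^{(i)}\neq0$.
\end{theoremx}

\begin{theoremx}\label{ThmB}
Assume (1)--(3) and $k_1\geq k_2+k_3$. Then $\dim H^1_f(\QQ,V)\leq2\operatorname{ord}_{\bx_0}L_p^{(1)}$. If all the finite local root numbers are $+1$, for example if $\gcd(N_1,N_2,N_3)=1$, then
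\[
L(f_1\otimes f_2\otimes f_3,\,r+2)\neq0\quad\Longrightarrow\quad H^1_f(\QQ,V)=0.
\]
\end{theoremx}

\begin{corollaryx}\label{CorC}
Let $A/\QQ$ be an elliptic curve without complex multiplication. Let $\varrho_1,\varrho_2$ be odd two-dimensional representations of a finite Galois group $\operatorname{Gal}(F/\QQ)$, with conductors prime to that of $A$ and $\det\varrho_1\det\varrho_2=1$. Suppose that $\varrho=\varrho_1\otimes\varrho_2$ is irreducible and $L(A,\varrho,1)\neq0$. Let $p\geq5$ be a prime dividing none of the conductors, such that
\begin{itemize}
\item $A[p]$ is irreducible (this holds whenever $p$ is supersingular);
\item neither $\varrho_i(\Frob_p)$ is scalar, and neither $\varrho_i$ is induced from a real quadratic field in which $p$ splits.
\end{itemize}
Then $\varrho$ occurs neither in $A(F)$ nor in the $p$-adic Tate module of the Tate--Shafarevich group of $A/F$.
\end{corollaryx}

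The assertion about $A(F)$ is due to Darmon--Rotger \cite{DR17}, and Huang \cite{Huang} gave a proof at supersingular primes. Their arguments show that Selmer classes are locally trivial at $p$, which says nothing about the Tate--Shafarevich group. The earlier bounds for Selmer groups of triple products that we know of either use complex multiplication to obtain an anticyclotomic Euler system \cite{ACR,CD}, or use level raising in weight two \cite{YLiu,Wang}.

To prove Theorem \ref{ThmA}, we deform one of the three families by allowing ramification at auxiliary primes $\ell\equiv1\pmod{p^n}$, as in the method of Taylor and Wiles \cite{TW}. In the limit this adds new variables to $X$. The diagonal class extends over these variables (Proposition \ref{NormRelation}) and keeps its local condition at $p$ (Proposition \ref{LocalCondition}). We choose the primes so that the differential of the Selmer complex is a generic alternating matrix to first order (Proposition \ref{Generic}). Its kernel is then generated by a deformation of the vector of Pfaffians, so $\kappa$ is a multiple of that vector. This is the required divisibility.

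Patching Galois cohomology with ultrafilters is due to Sweeting \cite{Sweeting}, and was applied to non-ordinary Selmer groups in \cite{LZ25}. The use of commutators to prescribe a Bockstein map appears, for twists by characters, in work of R.~Xu \cite{Xu}, who credits it to a manuscript of OpenAI and to Fan--Wan. Here the twists are replaced by non-abelian deformations.

We do not prove the opposite divisibility, except when $\kappa$ is non-zero at $\bx_0$. As in \cite{GGX}, the discs $X_i$ have to be small. The statements involving $L_p^{(i)}$ or complex $L$-values use the reciprocity law, which we quote as Theorem \ref{Reciprocity}. The two identities in Theorem \ref{ThmA} do not use it.

\subsection{Notation}

We write $\OO$ for the integers of $E$, and enlarge $E$ when convenient. Let $\Sigma$ be the set of primes dividing $Np$, and $G_\Sigma$ the Galois group of the maximal extension of $\QQ$ unramified outside $\Sigma$ and $\infty$. The cyclotomic character has Hodge--Tate weight $1$, and we fix a generator of $\Zp(1)$. For a curve $Y/\QQ$, we abbreviate $H^1_{\text{\'et}}(Y_{\overline\QQ},-)$ to $\Hg(Y,-)$. The maximal ideal of a complete local ring is denoted $\fn$. Cohomology with coefficients over such a ring means the inverse limit of cohomology modulo powers of $\fn$.

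In \S\S\ref{Curves}--\ref{Bounding} we number the forms so that hypothesis (3) holds for $f_3$, and we assume no inequality between the weights.

\section{Modular curves}\label{Curves}

Let $Y$ and $Y_i$ be the open modular curves of levels $\Gamma_1(N)\cap\Gamma_0(p)$ and $\Gamma_1(N_i)\cap\Gamma_0(p)$. For small levels we regard them as stacks, which is harmless because $p\geq5$. Fix degeneracy maps $\delta_i\colon Y\to Y_i$. Let $Q$ be a finite set of primes not dividing $Np$. We use the following covers, where $A$ denotes an elliptic curve with level structure.
\begin{itemize}
\item $Y_Q\to Y_3$ classifies a subgroup $C\subset A$ of order $\ell$ for each $\ell\in Q$.
\item The isomorphisms $C\cong A[\ell]/C$, for $\ell\in Q$, form a torsor over $Y_Q$ under $\prod_\ell\mathbb F_\ell^\times$. We let $\widetilde Y_Q\to Y_Q$ be its push-out to the maximal $p$-quotient $\Delta_Q$ of this group.
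\item $Z_Q\to Y$ classifies an ordered triple $(C_1,C_2,C_3)$ of \emph{distinct} subgroups of order $\ell$ for each $\ell\in Q$.
\end{itemize}
Given such a triple, projecting $C_3$ to $C_1$ along $C_2$ defines an isomorphism $\phi\colon C_3\cong A[\ell]/C_3$. We therefore have a finite morphism
\begin{equation}\label{Cycle}
Z_Q\to Y_1\times Y_2\times\widetilde Y_Q,\qquad (A,C_1,C_2,C_3)\mapsto\big(\delta_1(A/C_1),\ \delta_2(A/C_2),\ \delta_3(A,C_3,\phi)\big).
\end{equation}

Fix $\ell\in Q$. Let $\sfi$ and $\sfj$ be pull-back and push-forward along $Y_Q\to Y_{Q\setminus\{\ell\}}$. Let the correspondences
\[
\sfs\colon(A,C)\mapsto\sum_{C'\neq C}(A,C'),\qquad \sfw\colon(A,C)\mapsto(A/C,A[\ell]/C)
\]
act covariantly on cohomology. The Hecke operator $U_\ell=\sfw\sfs$ lifts to $\widetilde Y_Q$ and commutes with $\Delta_Q$.

\begin{lemma}\label{Dihedral}
Suppose $\ell\equiv1\pmod{Np^n}$. Take coefficients in a sheaf built from the $p$-adic Tate module, which is killed by $p^n$ and on which the isogeny $[\ell]$ acts trivially. Then
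\[
\sfs^2=\sfw^2=1,\quad \sfi\sfj=1+\sfs,\quad \sfj\sfi=2,\quad \sfj\sfs=\sfj,\quad \sfs\sfi=\sfi,\quad \sfj\sfw\sfi=T_\ell .
\]
Hence $U=U_\ell$ is invertible, and
\[
\sfs U\sfs=U^{-1},\quad (U+U^{-1})\sfi=\sfi T_\ell,\quad \sfj(U+U^{-1})=T_\ell\sfj,\quad \sfj U\sfi=T_\ell .
\]
\end{lemma}
\begin{proof}
Counting subgroups gives $\sfi\sfj=1+\sfs$, $\sfs^2=(\ell-1)\sfs+\ell$, $\sfj\sfi=\ell+1$, $\sfj\sfs=\ell\sfj$ and $\sfs\sfi=\ell\sfi$. The operator $\sfw^2$ is induced by $[\ell]$. Finally $\sfj\sfw\sfi$ is $T_\ell$ or its transpose, and these differ by $[\ell]$. The second list follows from the first.
\end{proof}

\section{Families of modular forms and Galois representations}

\subsection{Sheaves of analytic functions}

Let $\Lambda_i=\OO[[t_i]]$, with the weight $x^{\br_i}=x^{r_i}\exp(p^{a}t_i\log x)$ on $\Zp^\times$, where $a\geq1$. This describes an open disc about $r_i$, and $X_i$ is a closed disc inside it. To \emph{shrink} these discs is to increase $a$ or decrease $X_i$. A \emph{classical weight} of $X_i$ is an integer $w\geq r_i$ in $X_i$ with $w\equiv r_i\pmod{2(p-1)}$.

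Let $\mathsf T_i$ be one of the sets $\Zp^\times\times\Zp$ and $p\Zp\times\Zp^\times$. We take the second for exactly one $i$, and our arguments do not depend on which. Consider the $\Lambda_i$-valued functions on $\mathsf T_i$ which are homogeneous of weight $\br_i$ and analytic on discs of a fixed small radius. They form an $\fn$-adically complete module for the Iwahori subgroup, and so define a sheaf $\cA_i$ of functions on a subset of the Tate module \cite[\S4]{BSV}. The specialisation $\cA_{i,w}$ at a weight $w\geq0$ contains the lisse sheaves
\[
\Sym^w\subset\cP_w
\]
of polynomial and of locally polynomial functions.

The cohomology of $\cA_{i,w}$ carries a compact Hecke operator at $p$. It is $U_p$ or its transpose, according to the choice of $\mathsf T_i$. We normalise it by a diamond operator so that its eigenvalues on $p$-old forms are the roots of the Hecke polynomial, and call it $U_p$ in both cases. The \emph{control theorem} says that $\Sym^w\to\cA_{i,w}$ induces an isomorphism on the parts of rational cohomology of slope $<w+1$.

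\subsection{Galois representations}

\begin{definition}\label{Noble}
Let $\alpha_i,\beta_i$ be the roots of the Hecke polynomial of $f_i$ at $p$. We call the stabilisation attached to $\alpha_i$ \emph{noble} if $\alpha_i\neq\beta_i$ and either
\begin{itemize}
\item $k_i\geq2$ and $v_p(\alpha_i)<k_i-1$, or
\item $k_i=1$ and $M_i$ is not induced from a real quadratic field in which $p$ splits.
\end{itemize}
\end{definition}

The eigencurve is \'etale over weight space at such a point (see \cite{BD} for weight one). The following is standard: see \cite[\S\S4.6, 4.7, 6.3]{LZ16} and \cite[\S\S4, 5]{BSV}.

\begin{proposition}\label{Families}
After shrinking, there is a Coleman family $\cF_i$ through the chosen stabilisation, all of whose classical specialisations are noble. There is a free $\Lambda_i$-module $\bM_i$ of rank two with an action of $G_\Sigma$, and an equivariant map $\pr_i\colon\Hg(Y_i,\cA_i)\to\bM_i$, with the following properties.
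\begin{enumerate}
\item After inverting $p$, the map $\pr_i$ is the projection to the direct summand cut out by $\cF_i$. For $\ell\nmid Np$, the operator $T_\ell$ acts on $\bM_i$ as $\tr(\Frob_\ell^{-1})$. The determinant of $\bM_i$ is trivial on $G_{\QQ(\mu_{Np^\infty})}$.
\item The $(\varphi,\Gamma)$-module $D_i$ of $\bM_i$ over $X_i$ has a triangulation $0\to D_i^+\to D_i\to D_i^-\to0$. At a classical weight $w$, the module $\bM_i$ specialises to the representation of the corresponding newform. The specialisations of $D_i^+$ and $D_i^-$ are crystalline, of Hodge--Tate weights $0$ and $-w-1$, and their Frobenius eigenvalues are the roots $\alpha$ and $\beta$.
\end{enumerate}
\end{proposition}

Shrinking once more, we may assume that $G_\Sigma$ acts on each $\bM_i/p^n$ through a finite quotient.

Let $\fm$ be the maximal ideal of the unramified Hecke algebra attached to $f_3$. By Chebotarev's theorem, localisation of cohomology at $\fm$ is unchanged if finitely many $T_q$ are omitted.

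\begin{lemma}\label{Exact}
The functor $\Hg(Y_Q,-)_\fm$ is exact on direct limits of finite $p$-torsion sheaves which come from level structures at $p$ and $Q$. In particular it preserves flatness over the coefficient ring and commutes with base change.
\end{lemma}
\begin{proof}
Since $Y_Q$ is affine, $H^2$ vanishes. If a finite sheaf is trivialised at level $M$, then $T_q$ acts on $H^0$ as $1+q$ for all primes $q\equiv1\pmod{MNp}$. Suppose that $a_q(f_3)$ reduces to $2$ for all these $q$. Then the residual representation is unipotent on $G_{\QQ(\mu_{MNp})}$, so its semisimplification has abelian image. This is impossible for an odd irreducible representation. Hence $H^0_\fm=0$.
\end{proof}

\subsection{A perturbation lemma}

We need to deform $\pr_3$ modulo $p^n$, with a loss of precision which is independent of the auxiliary level. Let $\Lambda$ be $\OO$ or $\Lambda_3$, and let $S=\Lambda[[y]]$ for a finite set of variables $y$. A module is \emph{topologically free} if it is the $\fn$-adic completion of a free module.

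\begin{lemma}\label{Perturb}
Let $c\geq1$, $\nu\geq0$, $b=\nu+10c$ and $2b\leq n\leq\infty$. Let $H_0$ be a topologically free $\Lambda/p^n$-module. Let a monoid $G$ act $S$-linearly on $H=H_0[[y]]$, by operators which are independent of $y$ modulo $p^b$. Suppose we are given an action $\rho$ of $G$ on $(\Lambda/p^n)^2$, an equivariant map $\pi\colon H_0\to(\Lambda/p^n)^2$, a linear map $\iota$ in the other direction, and a central element $T\in G$, such that
\[
\pi\iota=p^c,\qquad T\equiv p^\nu\iota\pi\pmod{p^b}.
\]
Then, modulo $p^{n-b}$, the action $\rho$ lifts to an action $\tilde\rho$ on $S^2$, and $\pi$ lifts to an equivariant map $\tilde\pi\colon H\to S^2$.

If $n=\infty$, there is also a map $\tilde\iota$ with $\tilde\pi\tilde\iota=p^c$, such that the idempotent $p^{-c}\tilde\iota\tilde\pi$ is a $p$-adic limit of elements of $\Qp[T]$.
\end{lemma}
\begin{proof}
Lift $H_0$ to a topologically free $\Lambda$-module, and lift all the operators, preserving the congruences modulo $p^b$. Changing $\iota$ modulo $p^{n-c}$, we may assume that $\pi\iota=p^c$ exactly. Write $O(k)$ for $p^k$ times an integral operator.

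Put $e_0=p^{-c}\iota\pi$ and $x=p^{-\nu-c}T$. Then $e_0=O(-c)$ is idempotent and $x=e_0+O(9c)$, so $z=x^2-x=O(8c)$. Let $\phi\in Z\ZZ[[Z]]$ be the solution of $\phi-\phi^2=Z/(1+4Z)$. Then
\[
e=x+(1-2x)\phi(z)=e_0+O(7c)
\]
is idempotent. Each $g\in G$ commutes with $T$ up to $O(n)$, and hence with $e$ up to $O(n-\nu-3c)$. Define
\[
\theta=p^{-c}\pi e\iota=1+O(6c),\qquad \tilde\pi=\theta^{-1}\pi e=\pi+O(6c),\qquad \tilde\iota=e\iota=\iota+O(7c).
\]
Then $\tilde\pi\tilde\iota=p^c$. The operator $e-p^{-c}\tilde\iota\tilde\pi$ is idempotent and is $O(5c)$, so it is zero. The matrix $\tilde\rho(g)=p^{-c}\tilde\pi g\tilde\iota=\rho(g)+O(5c)$ is integral, and
\[
\tilde\rho(g)\tilde\pi=\tilde\pi ge=\tilde\pi g+O(n-\nu-3c).
\]
Composing on the right with $p^{-c}g'\tilde\iota$ shows that $\tilde\rho$ is multiplicative modulo $p^{n-b}$.

Now put $y=0$. We have $\pi x=\xi\pi+O(n-\nu-c)$, where $\xi=p^{-\nu-c}\rho(T)=1+O(8c)$. The series defining $e$ takes the value $1$ at $\xi$. Hence $\pi e=\pi+O(n-\nu-3c)$. It follows that $\tilde\pi\equiv\pi$ and $\tilde\rho\equiv\rho$ modulo $(y,p^{n-b})$.
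\end{proof}

\begin{corollary}\label{Projector}
After shrinking, we can choose $\bM_3$ and $\pr_3$ so that there is a Hecke-equivariant map $\iota_3\colon\bM_3\to\Hg(Y_3,\cA_3)_\fm$ with $\pr_3\iota_3$ a power of $p$, and with the following property. For every $k$ there are an integer $\nu$ and a polynomial $T_0$ over $\Lambda_3$ in $U_p$ and the $T_q$, such that $T_0\equiv p^\nu\iota_3\pr_3\pmod{p^{\nu+k}}$.
\end{corollary}
\begin{proof}
Put $H_0=\Hg(Y_3,\cA_{3,r_3})_\fm$. By the control theorem, multiplicity one and $\alpha_3\neq\beta_3$, the generalised eigenspace of our stabilisation in $H_0[1/p]$ is $M_3$. Since $U_p$ is compact, the projector onto it is a limit of polynomials in Hecke operators for the operator norm. So we can find $\pi,\iota,T$ as in Lemma \ref{Perturb}, with $\Lambda=\OO$ and $n=\infty$.

Shrink the disc until $\br_3\equiv r_3\pmod{p^b}$. By Lemma \ref{Exact} we can apply Lemma \ref{Perturb} to $\Hg(Y_3,\cA_3)_\fm$, with $y=t_3$. The resulting idempotent commutes with the Hecke operators and specialises to the above projector, so it cuts out $\cF_3$.
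\end{proof}

\subsection{Auxiliary weight variables}\label{Aux}

Let $\gamma_0,\dots,\gamma_s\in G_\Sigma$ be elements which fix $\mu_{Np^\infty}$ and have distinct eigenvalues on $M_3$. They will be chosen in \S\ref{Choice}. After shrinking, $\gamma_j$ has eigenvalues $\mu_j^{\pm1}\in\Lambda_3$ on $\bM_3$, and $\mu_j-\mu_j^{-1}$ divides a power of $p$. Put $S=\Lambda_3[[y_0,\dots,y_s]]$.

Let $b\geq1$, and let $Q=\{\ell_0,\dots,\ell_s\}$ consist of primes congruent to $1$ modulo $Np^n$. Define $\psi\colon\Delta_Q\to(S/p^n)^\times$ by sending a generator of $\mathbb F_{\ell_j}^\times$ to $1+p^by_j$. Let $\cA_3(\psi)$ be the twist of $\cA_3\hat\otimes S/p^n$ on $Y_Q$ by $\psi$. There is a natural map
\begin{equation}\label{Trace}
\Hg(\widetilde Y_Q,\cA_3)\to\Hg(Y_Q,\cA_3(\psi)),
\end{equation}
which is the trace map modulo $y$.

\begin{proposition}\label{Deform}
There is an integer $b$, and for each large $n$ a set $Q_n=\{\ell_{0,n},\dots,\ell_{s,n}\}$, with the following properties.
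\begin{enumerate}
\item A Frobenius element at $\ell_{j,n}$ acts as $\gamma_j$ on $\mu_{Np^n}$ and on each $\bM_i/p^n$. These elements tend to $\gamma_j$ in $G_\Sigma$.
\item There is a free $S/p^n$-module $\widetilde\bM_n$ with a continuous action of $G_{\Sigma\cup Q_n}$ which lifts $\bM_3/p^n$.
\item There is an equivariant map $\tilde\pi_n\colon\Hg(Y_{Q_n},\cA_3(\psi))\to\widetilde\bM_n$ which lifts
\[
\pi_n=\pr_3\circ\prod_j\sfj\,(U_{\ell_{j,n}}-\mu_j^{-1}).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
We first work modulo $(y,p^n)$, with primes as in (1), and add one prime $\ell$ at a time. Suppose that at the previous level we have Hecke-equivariant maps $\iota,\pi$ and a Hecke operator $T\equiv p^\nu\iota\pi\pmod{p^b}$. Write $U=U_\ell$ and $\mu=\mu_j$, and put
\[
P=U-\mu^{-1},\qquad \iota'=P\sfi\iota,\qquad \pi'=\pi\sfj P .
\]
As $T_\ell$ acts on $\bM_3/p^n$ by $\mu+\mu^{-1}$, Lemma \ref{Dihedral} gives
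\begin{equation}\label{Stabilise}
U\iota'=\mu\iota',\qquad \pi'U=\mu\pi',\qquad \pi'P\sfi=(\mu-\mu^{-1})^2\pi .
\end{equation}
The operator $\vartheta=U-U^{-1}$ anticommutes with $\sfs$, so $2\vartheta=\vartheta\sfi\sfj+\sfi\sfj\vartheta$. Multiply this by $UPT$ on the left and by $P$ on the right, and use $T\sfi\sfj=\sfi T\sfj$. We obtain
\[
(U^2-1)P^2T\equiv p^\nu(\mu^2-1)\,\iota'\pi'\pmod{p^b}.
\]
So the situation is reproduced at the new level, by $(U^2-1)P^2T$, $(\mu^2-1)\iota'$ and $\pi'$.

Start from $\iota_3$ and $\pr_3$, and add all $s+1$ primes. The final composite $\pi\iota$ is a scalar which is independent of the primes and divides a power of $p$. Rescaling $\iota$ and $T$, we make it equal to $p^c$. Now choose $T_0$ and $\nu$ as in Corollary \ref{Projector} with $k=10c$, and put $b=\nu+10c$.

By Chebotarev's theorem, choose $Q_n$ satisfying (1) modulo $p^{n+b}$ and avoiding the primes occurring in $T_0$. The final operator $T$ is a polynomial in $T_0$ and the $U_\ell$. It therefore acts on $H=\Hg(Y_{Q_n},\cA_3(\psi))_\fm$, formed modulo $p^{n+b}$, and commutes with the Galois action. By Lemma \ref{Exact}, $H$ is topologically free. Since $\psi$ is trivial modulo $p^by$, we can identify $H$ with $H_0[[y]]$ in such a way that all operators are independent of $y$ modulo $p^b$. Apply Lemma \ref{Perturb}. Continuity is clear from the formula for $\tilde\rho$.
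\end{proof}

\begin{lemma}\label{Cokernel}
Fix a classical weight $w$ of $X_3$ and $d\geq1$. The map from $\Hg(\widetilde Y_{Q_n},\Sym^w)_\fm\otimes\OO[y]$ to the specialisation of $\widetilde\bM_n/(y)^d$ at $w$ has cokernel killed by a power of $p$ independent of $n$.
\end{lemma}
\begin{proof}
Modulo $y$, the image contains $\prod_j(\mu_j-\mu_j^{-1})^2\pr_3\Hg(Y_3,\Sym^w)$, by \eqref{Stabilise}. This has finite index, by the control theorem. If $p^k$ kills the cokernel modulo $y$, then $p^{kd}$ kills the cokernel.
\end{proof}

\section{Diagonal classes}

\subsection{Diagonal classes in families}

Put $\Lambda=\Lambda_1\hat\otimes\Lambda_2\hat\otimes\Lambda_3$. Let $\br=(\br_1+\br_2+\br_3)/2$ be the weight which specialises to $r$ at $\bx_0$, and set
\[
\bT=\bM_1\hat\otimes\bM_2\hat\otimes\bM_3(\br+2),\qquad \bV=\bT\otimes_\Lambda\OO(X).
\]
Following \cite[\S8.1]{BSV}, consider the function
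\[
\mathrm{Det}(x_1,x_2,x_3)=\det(x_1,x_2)^{\br-\br_3}\det(x_1,x_3)^{\br-\br_2}\det(x_2,x_3)^{\br-\br_1}
\]
on $\mathsf T_1\times\mathsf T_2\times\mathsf T_3$, defined to be zero unless all three determinants are units. It is a section of $\cA_1\hat\otimes\cA_2\hat\otimes\cA_3(\br)$ over $Y$.

Let $Z$ be a finite \'etale cover of $Y$, with a finite map to a product $Y_1'\times Y_2'\times Y_3'$ of modular curves. Suppose that the three components are covered by isogenies of degree prime to $p$. These isogenies identify the coefficient sheaves, so the Gysin map sends $\mathrm{Det}$ to a class in $H^4$ of the product. Since the curves are affine, the Hochschild--Serre spectral sequence and the K\"unneth formula turn it into a class
\[
[Z]\in H^1\Big(\QQ,\ \widehat{\textstyle\bigotimes}_i\,\Hg(Y_i',\cA_i)(\br+2)\Big),
\]
unramified at the primes not dividing the levels.

\begin{definition}
Let $\kappa\in H^1(G_\Sigma,\bT)$ be the image under $\pr_1\otimes\pr_2\otimes\pr_3$ of the class $[Y]$ attached to $(\delta_1,\delta_2,\delta_3)$. A \emph{diagonal class} is an $\OO(X)$-linear combination of these classes, for varying $\delta_i$.
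\end{definition}

Until \S\ref{Sheaf} we fix the $\delta_i$. Put $R=\Lambda[[y_0,\dots,y_s]]$ and $\widetilde\bT_n=\bM_1\hat\otimes\bM_2\hat\otimes\widetilde\bM_n(\br+2)$. Applying \eqref{Trace} and $\pr_1\otimes\pr_2\otimes\tilde\pi_n$ to the class of the cycle \eqref{Cycle}, we obtain
\[
\kappa_n\in H^1(G_{\Sigma\cup Q_n},\widetilde\bT_n).
\]

\subsection{A norm relation}

For $\gamma\in G_\Sigma$ fixing $\mu_{Np^\infty}$, write $\tau_i=\tr(\gamma\mid\bM_i)$ and
\[
F(\gamma)=\tau_1^2+\tau_2^2+\tau_3^2-\tau_1\tau_2\tau_3-4 .
\]
If $\gamma$ has eigenvalues $\lambda_i^{\pm1}$ on $\bM_i$, then $\prod_{\pm,\pm}(1-\lambda_1^{\pm1}\lambda_2^{\pm1}\lambda_3)=\lambda_3^2F(\gamma)$. Hence
\begin{equation}\label{Square}
F(\gamma)^2=\det(1-\gamma\mid\bT).
\end{equation}

\begin{proposition}\label{NormRelation}
We have $\kappa_n\equiv\prod_jF(\gamma_j)\cdot\kappa$ modulo $(y,p^n)$.
\end{proposition}
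\begin{proof}
We remove the primes one at a time. Let $\ell\in Q$, and let $z$ and $z'$ be the classes modulo $p^n$ of $Z_Q$ and $Z_{Q\setminus\{\ell\}}$, with third components in $Y_Q$ and $Y_{Q\setminus\{\ell\}}$. The operators of \S\ref{Curves} act on the third factor.

Given $C_1\neq C_2$, there are $\ell-1$ choices of $C_3$. So $\sfj z=0$, and therefore $\sfs z=-z$. It follows that
\[
\sfj(U_\ell-\mu^{-1})z=-\sfj\sfw z .
\]
The class $\sfj\sfw z$ is that of the cycle $(A/C_1,A/C_2,A/C_3)$, taken over distinct triples. We compute it by inclusion and exclusion. Write $T^{(i)}$ for $T_\ell$ on the $i$-th factor. Transporting $\mathrm{Det}$ along an $\ell$-isogeny multiplies it by a power of $\ell$ with exponent a weight, and this is $1$ modulo $p^n$.
\begin{itemize}
\item The sum over all triples is $T^{(1)}T^{(2)}T^{(3)}z'$.
\item For the triples with $C_1=C_2$, take $A'=A/C_1$ as the parameter. Then $A$ runs over the $\ell$-isogenous quotients of $A'$, and the sum is $(T^{(3)})^2z'$. The other two coincidences are similar.
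\item The sum over $C_1=C_2=C_3$ is $(\ell+1)z'=2z'$.
\end{itemize}
Thus $\sfj\sfw z=\big(T^{(1)}T^{(2)}T^{(3)}-\sum_i(T^{(i)})^2+4\big)z'$. Finally, for $\ell=\ell_{j,n}$, the operator $T^{(i)}$ acts on $\bM_i/p^n$ as $\tr\gamma_j$.
\end{proof}

\section{Some $p$-adic Hodge theory}

\subsection{Local conditions}

The triangulations filter the $(\varphi,\Gamma)$-module $D$ of $\bV$, with eight graded pieces $D^{\pm\pm\pm}$ of rank one. Let $D^\bal$ be the submodule made up of the pieces with at least two plus signs. Let $D^{(i)}$ be the submodule made up of those with a plus sign in the $i$-th place. Each has rank four and is its own annihilator under the symplectic pairing on $\bV$.

At a classical point $\bw=(w_1,w_2,w_3)$, the pieces $D^{++-}$ and $D^{+--}$ have Hodge--Tate weights $(w_1+w_2-w_3)/2+1$ and $(w_1-w_2-w_3)/2$. We call $\bw$ \emph{balanced} if each $w_i$ is at most the sum of the other two. We call it \emph{$i$-dominant} if this fails for $w_i$. In these two cases $D/D^\bal$ and $D/D^{(i)}$, respectively, account for exactly the weights $\leq0$. The balanced points are Zariski dense in $X$.

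We use freely that the cohomology of a $(\varphi,\Gamma)$-module over an affinoid is computed by a perfect complex, commutes with base change, and satisfies local duality and the Euler characteristic formula \cite{KPX}. We also use that a de Rham extension of semistable objects is semistable \cite[\S6]{Berger}.

\begin{lemma}\label{LocalVanishing}
After shrinking $X$, the following hold at every point.
\begin{enumerate}
\item For $v\in\Sigma\setminus\{p\}$, the cohomology of $\bV$ over $\QQ_v$ vanishes in all degrees.
\item The groups $H^0$ and $H^2$ vanish for each $D^{\pm\pm\pm}$, and for $\Hom(D_3^+,D_3^-)$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to check this at $\bx_0$. The Weil--Deligne representation of $V$ at $v$ is pure of weight $-1$, so $H^0=0$. Duality and the Euler characteristic formula give (1). The crystalline Frobenius on $D^{\pm\pm\pm}$ has complex absolute value $p^{-1/2}$, so it is neither $1$ nor $p^{-1}$. On $\Hom(D_3^+,D_3^-)$ it is $\beta_3/\alpha_3$, which is not $1$ and has absolute value $1$.
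\end{proof}

So $H^1(\Qp,\bV)$ is locally free of rank eight, and
\[
L_\bal=H^1(\Qp,D^\bal),\qquad L_i=H^1(\Qp,D^{(i)})
\]
are direct summands of rank four. Each is its own annihilator under local duality.

\begin{lemma}\label{Panchishkin}
Let $D'$ be a crystalline $(\varphi,\Gamma)$-module over $E$ with Hodge--Tate weights $\leq0$, whose Frobenius eigenvalues have absolute value $p^{-1/2}$. Then every de Rham extension of the trivial module by $D'$ splits. Consequently the fibre of $L_\bal$ at a balanced point, and that of $L_i$ at an $i$-dominant point, is $H^1_f(\Qp,\bV_\bw)$.
\end{lemma}
\begin{proof}
The extension is semistable, and its monodromy vanishes because $p^{-1}$ is not an eigenvalue. It splits as a $\varphi$-module because $1$ is not an eigenvalue. The splitting respects the filtration, because $\mathrm{Fil}^0$ is everything. Hence $H^1_f$ is contained in the fibre in question, and both have dimension four.
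\end{proof}

\subsection{Passage to the limit}

Fix a non-principal ultrafilter $\mathcal U$ on the indices $n$, and bases of the $\widetilde\bM_n$ lifting a basis of $\bM_3$. The group $G_{\Qp}$ is topologically finitely generated. So modulo each power of $\fn$, there are only finitely many possibilities for the restrictions of $\widetilde\bM_n$ and $\kappa_n$ to it. Taking limits along $\mathcal U$, we obtain representations $\widetilde\bM$ over $S$ and $\widetilde\bT$ over $R$ of $G_{\Qp}$, and a class $\tilde\kappa_p\in H^1(\Qp,\widetilde\bT)$. We write $\widetilde\bM_{w,d}$ for the specialisation of $\widetilde\bM[1/p]/(y)^d$ at $w$, and similarly for the other objects.

\begin{proposition}\label{deRham}
Let $\bw$ be a classical point and $d\geq1$. Then $\widetilde\bM_{w_3,d}$ is crystalline. If $\bw$ is balanced, the extension of $E$ by $\widetilde\bT_{\bw,d}$ defined by $\tilde\kappa_p$ is de Rham.
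\end{proposition}
\begin{proof}
We use the following theorem of T.~Liu \cite{TLiu}. Let $K/\Qp$ be finite and let $W$ be a lattice in a representation of $G_K$. Suppose that every $W/p^k$ is a subquotient of a semistable representation with Hodge--Tate weights in a fixed interval. Then $W[1/p]$ is semistable.

Put $H_n=\Hg(\widetilde Y_{Q_n},\cP_{w_3})_\fm$. It is torsion-free by Lemma \ref{Exact}. Rationally it is a sum of representations attached to cuspidal automorphic representations of weight $w_3+2$, whose level at $p$ is bounded independently of $n$. Only finitely many inertial types occur at $p$. By local-global compatibility \cite{Saito}, all the $H_n$ therefore become semistable over one finite extension $K$. By Lemma \ref{Cokernel} and Liu's theorem, $\widetilde\bM_{w_3,d}$ is semistable over $K$.

This representation is a successive extension of copies of the crystalline representation $\widetilde\bM_{w_3,1}$, so it is semistable over $\Qp$. All its Frobenius eigenvalues have the same absolute value, so it is crystalline.

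Let $\bw$ be balanced. Then the exponents in $\mathrm{Det}$ are non-negative integers, and $\mathrm{Det}$ is a section of $\bigotimes_i\cP_{w_i}$ up to a Tate twist. The specialisation of $\kappa_n$ is thus the image of a class with coefficients in a Tate twist of $\bM_{1,w_1}\otimes\bM_{2,w_2}\otimes H_n$. After adding level at $p$, this class is a combination of Abel--Jacobi images of generalised diagonal cycles on Kuga--Sato varieties. It therefore defines a de Rham extension $W_n$ by \cite{NN}, and $W_n$ is semistable over $K$.

Fix $k$. For $\mathcal U$-almost all $n$, the extension defined by $\tilde\kappa_p$ is, modulo $p^k$, a push-out of $W_n/p^k$. So it is a quotient of the direct sum of $W_n$ and a lattice in $\widetilde\bT_{\bw,d}$. Liu's theorem applies again.
\end{proof}

\begin{proposition}\label{LocalCondition}
For each $d$, the triangulation of $D_3$ lifts uniquely to the $(\varphi,\Gamma)$-module of $\widetilde\bM$ over $\OO(X_3)[y]/(y)^d$. Let $\widetilde D^\bal\subset\widetilde D$ be the resulting balanced submodule for $\widetilde\bT$ over $\OO(X)[y]/(y)^d$. Then $\tilde\kappa_p$ lies in $H^1(\Qp,\widetilde D^\bal)$.
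\end{proposition}
\begin{proof}
Suppose that the triangulation has been lifted modulo $(y)^d$. Its lifts modulo $(y)^{d+1}$ as a direct summand form a torsor under $\Hom(D_3^+,D_3^-)\otimes(y)^d/(y)^{d+1}$. The obstruction to finding a $(\varphi,\Gamma)$-stable lift lies in $H^1$ of this module, and two stable lifts differ by an element of $H^0$. By Lemma \ref{LocalVanishing}, lifts are unique, both over $X_3$ and at each point. By the same lemma, the obstruction is a section of a vector bundle on $X_3$, compatible with specialisation.

At a classical weight $w$, the representation $\widetilde\bM_{w,d+1}$ is crystalline. As $\alpha\neq\beta$, the $\alpha$-eigenline deforms to a free rank one summand of its crystalline module, and this is transverse to the Hodge filtration. It defines a lift of the triangulation \cite[\S2.5]{BC}. So the obstruction vanishes at all classical weights, and is zero.

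By Lemma \ref{LocalVanishing}, $H^1(\Qp,\widetilde D/\widetilde D^\bal)$ is locally free over $\OO(X)[y]/(y)^d$ and commutes with specialisation. The image of $\tilde\kappa_p$ in it vanishes at each balanced point, by Proposition \ref{deRham} and Lemma \ref{Panchishkin}. Hence this image is zero.
\end{proof}

The same argument without auxiliary primes shows that the localisation of $\kappa$ lies in $L_\bal$.

\subsection{The $p$-adic $L$-functions}\label{LSection}

The module $L_\bal/(L_\bal\cap L_i)$ is free of rank one. For $i=1$, for instance, it is $H^1(\Qp,D^{-++})$. Choose a basis, and let $\cL_i(\kappa)\in\OO(X)$ be the coordinate of the localisation of a diagonal class $\kappa$.

A \emph{test vector} $\breve f_i$ is a linear combination of the forms $f_i(az)$ with $a\mid N/N_i$. We quote the following result, stated for $i=1$. The other cases are obtained by permuting the indices.

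\begin{theorem}[Andreatta--Iovita, Bertolini--Seveso--Venerucci, Huang]\label{Reciprocity}
Fix test vectors. If $X$ is small enough, there is an element $L_p^{(1)}\in\OO(X)$ with the following properties.
\begin{enumerate}
\item If $k_1=k_2+k_3+2t$ with $t\geq0$, then $L_p^{(1)}(\bx_0)$ is a non-zero multiple of
\[
\prod_{\xi_2\in\{\alpha_2,\beta_2\},\ \xi_3\in\{\alpha_3,\beta_3\}}\big(1-\beta_1\xi_2\xi_3\,p^{-r-2}\big)\cdot\big\langle\breve f_1^{\,*},\ \delta^t\breve f_2\cdot\breve f_3\big\rangle .
\]
Here $\delta$ is the Maass--Shimura operator and $*$ conjugates Fourier coefficients. The same formula holds at the other $1$-dominant points.
\item There is a diagonal class $\kappa$ such that $L_p^{(1)}\in\cL_1(\kappa)\,\OO(X)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The function is constructed in \cite{AI}; see also \cite{Huang} for (1). Part (2) is the explicit reciprocity law, proved in \cite[Theorem A]{BSV} for Hida families and in \cite{Huang} for finite slope. It says that $L_p^{(1)}$ is the image of $\kappa$ under a linear map $H^1(\Qp,D^{-++})\to\OO(X)$. This map is Perrin-Riou's logarithm, paired with the interpolated de Rham classes $\eta_{\cF_1}\otimes\omega_{\cF_2}\otimes\omega_{\cF_3}$ of \cite[\S6]{LZ16}. At the balanced points the identity is Huang's $p$-adic Gross--Zagier formula, and these points are Zariski dense.
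\end{proof}

\section{Bounding the Selmer group}\label{Bounding}

\subsection{Cohomological preliminaries}\label{Prelim}

By Lemma \ref{LocalVanishing}, no local conditions are needed away from $p$, and the local complex at $p$ is concentrated in degree one. For a direct summand $L$ of $H^1(\Qp,\bV)$, define the Selmer complex
\[
\widetilde C_L=\operatorname{Cone}\Big(R\Gamma(G_\Sigma,\bV)\to\big(H^1(\Qp,\bV)/L\big)[-1]\Big)[-1].
\]
It is perfect and commutes with base change \cite[\S1]{Pot}. Its fibres have cohomology only in degrees $1$ and $2$, and $H^1$ consists of the global classes with localisation in $L$. If $L$ has rank four, the Euler characteristic is zero. We write $\widetilde C_\bal$ and $\widetilde C_i$ for the complexes attached to $L_\bal$ and $L_i$. Global duality \cite[Theorem 1.16]{Pot} identifies each of them with its own dual, shifted by $[-3]$.

Let $m$ be the dimension of $H^1$ of the fibre of $\widetilde C_\bal$ at $\bx_0$. Fix cocycles $a_1,\dots,a_m\colon G_\Sigma\to V$ representing a basis.

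Put $\ad=\End(M_3)$, acting on $V$ through the third factor. Then
\begin{equation}\label{Adjoint}
\text{a class in $H^1(G_\Sigma,\ad)$ which is crystalline at $p$ is zero.}
\end{equation}
Indeed, at $v\neq p$ we have $H^0(\QQ_v,\ad(1))=0$ by purity, so the class lies in $H^1_f(\QQ,\ad)$. The scalar part of this group vanishes by class field theory. Newton and Thorne \cite{NT} prove that the trace zero part vanishes for every newform of weight $\geq2$ without complex multiplication by a subfield of $\QQ(\mu_{p^\infty})$. This applies because $p\nmid N_3$.

Define $*\colon V\otimes V\to\ad(1)$ by $\tr(\phi\,(x*x'))=\langle\phi x,x'\rangle$ for $\phi\in\ad$, where $\langle\ ,\ \rangle$ is the symplectic pairing. We use the same symbol for the induced cup product.

\begin{lemma}
There are cochains $\xi_{ik}\colon G_\Sigma\to\ad(1)$ with $d\xi_{ik}=a_i*a_k$.
\end{lemma}
\begin{proof}
By \eqref{Adjoint} and Poitou--Tate duality, it suffices to show that $a_i*a_k$ is locally trivial. Away from $p$, the class $a_i$ is already trivial. At $p$, we must show that $\phi a_i$ is orthogonal to $a_k$ for all $\phi\in H^0(\Qp,\ad)$. Such a $\phi$ preserves $D_3^+$ by Lemma \ref{LocalVanishing}(2). It therefore preserves the fibre of $L_\bal$, which is isotropic.
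\end{proof}

\subsection{Choice of auxiliary primes}\label{Choice}

\begin{lemma}
There is an element $\gamma\in G_\Sigma$ which fixes $\mu_{Np^\infty}$, has distinct eigenvalues on $M_3$, and has no eigenvalue $1$ on $V$.
\end{lemma}
\begin{proof}
Let $\mathbf H\subset\prod_i\SL(M_i)$ be the Zariski closure of the image of $G_{\QQ(\mu_{Np^\infty})}$. The conditions on eigenvalues are open, so it suffices to satisfy them in $\mathbf H$.

The Lie algebra of $\mathbf H$ is a $G_\QQ$-submodule of $\bigoplus_i\ad^0M_i$. Since $V$ is absolutely irreducible, $\ad^0M_3$ shares no constituent with $\ad^0M_1$ or $\ad^0M_2$. So the Lie algebra contains its own projection $\mathfrak h_3$ to the third factor.

If $\mathfrak h_3$ were zero, the image of $G_\QQ$ on $M_3$ would have finite commutator subgroup. Its Lie algebra would then be scalar, whereas $M_3$ has distinct Hodge--Tate weights. Nor is $\mathfrak h_3$ a nilpotent line, as $M_3$ is irreducible. Hence $\mathbf H$ contains a maximal torus of $1\times1\times\SL(M_3)$, and a general element of this torus will do.
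\end{proof}

Let $h\in\ad$ act as $+1$ and $-1$ on the two eigenlines of $\gamma$. The form $(x,x')_h=\langle hx,x'\rangle$ on $V$ is symmetric and non-degenerate. Let $G'\subset G_\Sigma$ be the subgroup acting trivially on $M_1,M_2,M_3$ and $\mu_{Np^\infty}$. For $z\in G'$ put
\[
\Phi(z)=\big(\tr(h\,\xi_{ik}(z))\big)_{1\leq i,k\leq m}.
\]

\begin{lemma}\label{Commutators}
Let $s=m(m-1)/2$. There are commutators $z_1,\dots,z_s$ of elements of $G'$ such that the $\Phi(z_j)$ form a basis of the alternating $m\times m$ matrices.
\end{lemma}
\begin{proof}
The Lie algebra of $G_\Sigma/G'$ is reductive, and it acts on $V$ semisimply and without invariants. So $H^1(G_\Sigma/G',V)=0$, and the $a_i$ remain linearly independent on $G'$. The vectors $\mathbf a(\sigma)=(a_i(\sigma))_i$, for $\sigma\in G'$, span a subrepresentation of $V^m$. By Schur's lemma they span all of $V^m$.

For $\sigma,\tau\in G'$ we have $\xi_{ik}(\sigma\tau)=\xi_{ik}(\sigma)+\xi_{ik}(\tau)-a_i(\sigma)*a_k(\tau)$. Therefore
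\[
\Phi(\sigma\tau\sigma^{-1}\tau^{-1})_{ik}=(a_i(\tau),a_k(\sigma))_h-(a_i(\sigma),a_k(\tau))_h .
\]
This is an alternating matrix which depends bilinearly on $(\mathbf a(\sigma),\mathbf a(\tau))$. Evaluating the bilinear map on vectors with a single non-zero component gives each elementary alternating matrix.
\end{proof}

We now apply \S\ref{Aux} with
\[
\gamma_0=\gamma,\qquad \gamma_j=z_j\gamma\quad(1\leq j\leq s).
\]
These elements all act in the same way on $M_1,M_2,M_3$. By \eqref{Square}, each $F(\gamma_j)$ is non-zero at $\bx_0$.

\subsection{The patched Selmer complex}\label{Patched}

Write $G_n=G_{\Sigma\cup Q_n}$. For a finitely generated $R$-module $B$, put
\[
C^\bullet(B)=\varprojlim_k\ \prod_{\mathcal U}C^\bullet\big(G_n,\widetilde\bT_n\otimes B/\fn^k\big),
\]
where $\prod_{\mathcal U}$ is the ultraproduct. This is an exact functor of $B$, by the Artin--Rees lemma. So $C^\bullet(R)$ has flat terms and $C^\bullet(B)=C^\bullet(R)\otimes B$. Since $\#Q_n$ is constant, the groups $H^q(G_n,\widetilde\bT_n\otimes B/\fn^k)$ have order bounded independently of $n$. They vanish for $q>2$. Hence cohomology commutes with the inverse limit, and $C^\bullet(R)$ is perfect. The classes $\kappa_n$ define an element $\tilde\kappa\in H^1(C^\bullet(R))$.

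By a \emph{place} we now mean either a prime of $\Sigma$ or one of the sequences $\boldsymbol\ell_j=(\ell_{j,n})_n$. The same construction gives a local complex $C_v^\bullet$ at each place $v$. For $v\in\Sigma$, it computes the usual cohomology of the limit representation.

We also use these constructions for fixed representations of $G_\Sigma$, such as $\ad$ and $E(1)$, by choosing a lattice and inverting $p$ at the end. Cup products, the invariant maps $\inv_v$ and the reciprocity law $\sum_v\inv_v=0$ are inherited from finite level. The complex $C^\bullet_v(V)$ is acyclic for every $v\neq p$. At $\boldsymbol\ell_j$ this is because $\gamma-1$ is invertible on $V$.

Let $\cB_0=E[[t_1,t_2,t_3]]$ be the completed local ring of $X$ at $\bx_0$, and let $\cB=\cB_0[[y_0,\dots,y_s]]$. The modules $H^1(\Qp,\widetilde D^\bal)$ of Proposition \ref{LocalCondition}, for varying $d$, define a rank four summand $\widetilde L$ of the free module $H^1(\Qp,\widetilde\bT)\otimes\cB$. Let $\widetilde C$ be the Selmer complex formed from $C^\bullet(R)\otimes\cB$ and $\widetilde L$, as in \S\ref{Prelim}.

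\begin{lemma}\label{Specialise}
The complex $\widetilde C$ is represented by $[\cB^m\xrightarrow{\ \partial\ }\cB^m]$ in degrees $1$ and $2$, with $\partial\equiv0\pmod\fn$, and $\tilde\kappa$ lies in $\ker\partial$. Modulo $y$, the complex becomes $\widetilde C_\bal\otimes\cB_0$, and $\tilde\kappa$ becomes a unit multiple of $\kappa$.
\end{lemma}
\begin{proof}
Modulo $y$, the cone of inflation from $G_\Sigma$ to $G_n$ is a sum of complexes $[\bT(-1)\xrightarrow{\Frob_\ell-1}\bT(-1)]$, with coefficients reduced modulo $\fn^k$. Its cohomology is killed by $\prod_j\det(1-\gamma_j\mid\bT)$, which is a unit in $\cB_0$. This identifies $\widetilde C$ modulo $y$, and so determines the shape of its minimal representative. The assertions about $\tilde\kappa$ are Propositions \ref{LocalCondition} and \ref{NormRelation}.
\end{proof}

\subsection{The differential to first order}

A tangent vector $\mathbf v=(v_0,\dots,v_s)\in E^{s+1}$ defines a map $\cB\to E[\epsilon]/\epsilon^2$, by $t_i\mapsto0$ and $y_j\mapsto v_j\epsilon$. Along it, the Galois action on $M_3$ is deformed to $(1+\epsilon c_{\mathbf v}(g))g$. Here $c_{\mathbf v}\in C^1(\ad)$ is a patched cocycle which depends linearly on $\mathbf v$. Let $\sigma_j=(\sigma_{j,n})_n$ be generators of tame inertia at $\boldsymbol\ell_j$ which map to our generator of $\Zp(1)$.

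\begin{lemma}\label{Inertia}
There are constants $\theta_j\in E^\times$ such that $c_{\mathbf v}(\sigma_j)=\theta_jv_jh$.
\end{lemma}
\begin{proof}
By linearity we may take $\mathbf v$ to be a standard basis vector. Put $C=c_{\mathbf v}(\sigma_j)$. Since $\ell_{j,n}\to1$ in $\Zp$, the tame relation between Frobenius and inertia shows that $C$ commutes with $\gamma$.

Let $\ell=\ell_{j,n}$, and consider $\Hg(\widetilde Y_{Q_n},\Sym^{r_3})_\fm$. It is a lattice in a sum of two-dimensional representations whose determinants are trivial modulo $p^n$ on $G_{\QQ_\ell}$. So for $g\in G_{\QQ_\ell}$, the operator $g+g^{-1}$ commutes with $G_\QQ$ modulo $p^n$. On the part where the $\ell$-component of $\Delta_{Q_n}$ acts through a character $\chi$, local-global compatibility \cite{Carayol} shows that inertia at $\ell$ has semisimplification $\chi\oplus\chi^{-1}$. Hence
\[
\sigma_{j,n}+\sigma_{j,n}^{-1}=\langle\sigma_{j,n}\rangle+\langle\sigma_{j,n}\rangle^{-1},
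\]
where $\langle\sigma_{j,n}\rangle$ is a generator of that component.

By Lemma \ref{Cokernel}, both relations pass to the limit of the $\widetilde\bM_n$ over $E[\epsilon]/\epsilon^3$, taken along $t_3=0$ and $y=\epsilon\mathbf v$. As $M_3$ is absolutely irreducible, the first says that $g+g^{-1}$ is scalar. This forces $\det g=1$ whenever $g$ is non-scalar modulo $\epsilon$. Applying it to Frobenius and to $\sigma_j$ times Frobenius gives $\tr C=0$. So $C$ is a multiple of $h$.

The element $\langle\sigma_j\rangle$ acts as $(1+p^bv_j\epsilon)^{e}$ for some $e\in\Zp^\times$. The coefficient of $\epsilon^2$ in the second relation gives $C^2=(ep^bv_j)^2$, and the lemma follows.
\end{proof}

We will use the standard formula for the tame symbol. If $x$ is an unramified cocycle at $\boldsymbol\ell_j$ with values in $\ad(1)$, then
\begin{equation}\label{Tame}
\inv_{\boldsymbol\ell_j}(c_{\mathbf v}\cup x)=\pm\tr\big(c_{\mathbf v}(\sigma_j)\,x(\gamma_j)\big),
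\end{equation}
with a universal sign. Here we have identified Frobenius with its limit $\gamma_j$.

For $1\leq j\leq s$, let $\mathbf v_j$ have coordinates $\theta_j^{-1}$ in position $j$ and $-\theta_0^{-1}$ in position $0$, and zero elsewhere.

\begin{lemma}\label{Trivial}
The cocycle $c=c_{\mathbf v_j}$ is a coboundary at every $v\in\Sigma$.
\end{lemma}
\begin{proof}
Let $x\in H^1(G_\Sigma,\ad(1))$. It is a homomorphism on $G'$, so $x(z_j)=0$ and $x(\gamma_j)=x(\gamma_0)$. By \eqref{Tame}, the invariants of $c\cup x$ at the auxiliary places sum to zero. Hence so do the invariants at $\Sigma$.

By Poitou--Tate duality, the localisations of $c$ at $\Sigma$ are those of a class in $H^1(G_\Sigma,\ad)$. This class is crystalline at $p$ by Proposition \ref{deRham}, so it is zero by \eqref{Adjoint}.
\end{proof}

\begin{proposition}\label{Generic}
Suppose $m\geq2$. In suitable bases, the derivative of $\partial$ along $\mathbf v_j$ is $\Phi(z_j)$, for $j=1,\dots,s$.
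\end{proposition}
\begin{proof}
Let $\widetilde H^1$ and $\widetilde H^2$ be the cohomology groups of $\widetilde C$ modulo $\fn$. The derivative is the connecting map $\beta_j\colon\widetilde H^1\to\widetilde H^2$ for the deformation along $\mathbf v_j$.

Let $Z_L\subset C^1_p(V)$ be the space of cocycles satisfying the balanced condition. An element of $\widetilde H^2$ is represented by a pair $(\omega,e_p)$, where $\omega\in C^2(V)$ is a cocycle and $e_p\in C^1_p(V)/Z_L$ satisfies $de_p=\omega_p$. Choose $e_v$ with $de_v=\omega_v$ at the other places. Choose $\eta\in C^2(E(1))$ with $d\eta=\omega\cup a_k$, and put
\[
\lambda_k(\omega,e_p)=\sum_v\inv_v(e_v\cup a_k-\eta_v).
\]
This is independent of $\eta$ by reciprocity. It is independent of the $e_v$ because $Z_L$ is isotropic and the other local complexes are acyclic. It vanishes on a coboundary $(dx,x_p)$, as one sees by taking $e_v=x_v$ and $\eta=x\cup a_k$. So $\lambda_k$ is a linear form on $\widetilde H^2$.

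Put $c=c_{\mathbf v_j}$, and write $c=d\phi_v$ at $v\in\Sigma$, using Lemma \ref{Trivial}. At $p$, the map $1-\epsilon\phi_p$ is an isomorphism from the constant deformation to ours. It respects the triangulations, by their uniqueness. So $(1-\epsilon\phi_p)a_i$ satisfies the deformed local condition, and
\[
\beta_j(a_i)=(c\cup a_i,\ \phi_pa_i).
\]
To evaluate $\lambda_k$ on this pair, take
\[
\eta=-c\cup\xi_{ik},\qquad e_v=\phi_va_i\quad(v\in\Sigma),\qquad e_v=-c\cup x_i\quad(v\text{ auxiliary}),
\]
where $x_i=(\gamma-1)^{-1}a_i(\gamma)$. The last choice is allowed because $a_i$ takes the same value at all of $\gamma_0,\dots,\gamma_s$, so that $a_i=dx_i$ at each auxiliary place.

At $v\in\Sigma$ we have $e_v\cup a_k-\eta_v=d(\phi_v\cup\xi_{ik})$, whose invariant is zero. At an auxiliary place we have
\[
e_v\cup a_k-\eta_v=c\cup(\xi_{ik}-x_i*a_k),
\]
and the second factor is an unramified cocycle. By Lemma \ref{Inertia} and \eqref{Tame}, only $\boldsymbol\ell_j$ and $\boldsymbol\ell_0$ contribute, and the terms $x_i*a_k$ cancel. Since $\xi_{ik}(z_j\gamma)=\xi_{ik}(z_j)+\xi_{ik}(\gamma)$, we find
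\[
\lambda_k(\beta_j(a_i))=\pm\tr\big(h\,\xi_{ik}(z_j)\big)=\pm\Phi(z_j)_{ik}.
\]
The $\Phi(z_j)$ span the alternating matrices and $m\geq2$, so the $\lambda_k$ are linearly independent. They are therefore coordinates on the $m$-dimensional space $\widetilde H^2$. Changing all their signs if necessary gives the result.
\end{proof}

\subsection{Pfaffians}

\begin{lemma}\label{Pfaffian}
Let $m\geq1$, and let $\Psi$ be the generic alternating $m\times m$ matrix. Let $B$ be the power series ring over $\cB_0$ in its entries above the diagonal, and let $I$ be the ideal they generate. Let $\partial$ be a matrix over $B$ with $\partial\equiv\Psi$ modulo $(t_1,t_2,t_3)+I^2$, and suppose $\ker\partial\neq0$.

Then $m$ is odd, and $\adj\partial=\mathbf p\,\mathbf q$ for a column vector $\mathbf p$ and a row vector $\mathbf q$. Moreover $\ker\partial=B\mathbf p$, and the entries of $\mathbf p$ and of $\mathbf q$ generate the same ideal.
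\end{lemma}
\begin{proof}
Since $\det\partial=0$ we have $\det\Psi=0$, so $m$ is odd. If $m=1$ then $\partial=0$, and we take $\mathbf p=\mathbf q=1$.

Let $m\geq3$, and let $P$ be the column of signed submaximal Pfaffians of $\Psi$. Then $\adj\Psi=PP^t$. Over the polynomial ring $E[\Psi]$, the entries of $P$ generate an ideal of height three, and the sequence
\begin{equation}\label{BE}
0\to E[\Psi]\xrightarrow{P}E[\Psi]^m\xrightarrow{\Psi}E[\Psi]^m\xrightarrow{P^t}E[\Psi]
\end{equation}
is exact, by Buchsbaum--Eisenbud \cite{BE}.

The matrix $\adj\partial$ is non-zero, so it has rank one. As $B$ is factorial, it can be written $\mathbf p\,\mathbf q$. Modulo the $t_i$, the lowest degree parts of $\mathbf p$ and $\mathbf q$ have product $PP^t$. The entries of $P$ have no common factor, so after rescaling these parts are $P$ and $P^t$.

Thus the reduction of the complex
\[
0\to B\xrightarrow{\mathbf p}B^m\xrightarrow{\partial}B^m\xrightarrow{\mathbf q}B
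\]
modulo the $t_i$ has a complete filtration with associated graded \eqref{BE}. The reduction is therefore exact, and by Nakayama's lemma so is the complex. This gives $\ker\partial=B\mathbf p$. It also gives $\operatorname{Ext}^3_B(B/(\mathbf q),B)=B/(\mathbf p)$, whence $(\mathbf q)\subset(\mathbf p)$. The same argument for $-\partial^t$ gives the other inclusion.
\end{proof}

\section{The Selmer sheaf}\label{Sheaf}

\subsection{The Selmer sheaves}\label{SheafDef}

\begin{definition}
We put $\cS_\bal=H^2(\widetilde C_\bal)$ and $\cS_i=H^2(\widetilde C_i)$.
\end{definition}

Being top cohomology groups, these coherent sheaves commute with specialisation. By duality and Lemma \ref{Panchishkin}, the fibre of $\cS_\bal$ at a balanced point $\bw$, and that of $\cS_i$ at an $i$-dominant point, is $H^1_f(\QQ,\bV_\bw)^*$.

Represent $\widetilde C_\bal$ by a complex $[P^1\to P^2]$ of projective modules. A diagonal class $\kappa$ is then an element of $P^1$. We let $\ind(\kappa)$ be the ideal generated by its images under all linear forms on $P^1$. This does not depend on the representative, and it is the unit ideal at a point exactly when $\kappa$ has non-zero specialisation there.

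\subsection{Proof of Theorem \ref{ThmA}}

If $\kappa=0$, take $u=0$. Otherwise, we first work over $\cB_0$. The complex $\widetilde C$ does not depend on the maps $\delta_i$. So by Lemma \ref{Specialise} and linearity, $\kappa$ lifts to $\ker\partial$. In particular $m\geq1$.

Restrict the variables $y$ to the span of $\mathbf v_1,\dots,\mathbf v_s$. By Lemma \ref{Commutators} and Proposition \ref{Generic}, a linear change of variables puts us in the situation of Lemma \ref{Pfaffian}. Apply that lemma and then set $y=0$. We find that $\widetilde C_\bal\otimes\cB_0$ is represented by a square matrix $\partial_0$ with
\[
\det\partial_0=0,\qquad \adj\partial_0=\mathbf p_0\mathbf q_0,\qquad \kappa=a\,\mathbf p_0\quad\text{for some }a\in\cB_0 .
\]
The entries of $\mathbf p_0$ and of $\mathbf q_0$ generate the same ideal $J$, which is non-zero because $\kappa\neq0$. Therefore
\begin{equation}\label{First}
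\Fitt_1(\cS_\bal)=J^2,\qquad \ind(\kappa)=aJ .
\end{equation}

Now fix $i$ and put $L^+=L_\bal+L_i$. The quotients $L^+/L_\bal$ and $L^+/L_i=L_\bal/(L_\bal\cap L_i)$ are free of rank one, and local duality pairs them perfectly. Choose a basis $e$ of the first. Let $\mathbf b$ be a column vector representing its image under the connecting map to $H^2(\widetilde C_\bal)$. Then $\widetilde C_{L^+}$ is represented by the matrix $(\partial_0\ \ \mathbf b)$.

The complex $\widetilde C_i$ is the mapping fibre of $\widetilde C_{L^+}\to(L^+/L_i)[-1]$. So it is represented by a matrix
\[
\begin{pmatrix}\partial_0&\mathbf b\\ \lambda&*\end{pmatrix},
\]
where the row $\lambda$ induces $\cL_i$ on $\ker\partial_0$. Since $\det\partial_0=0$, the determinant of this matrix is $-\lambda(\mathbf p_0)\,\mathbf q_0(\mathbf b)$.

Global duality identifies the minimal complex of $\widetilde C_\bal\otimes\cB_0$ with its dual. It sends $\mathbf p_0$ to a row vector $\mathbf p_0^*$ which kills the image of $\partial_0$ and whose entries generate $J$. As $\partial_0$ has rank $m-1$, we have $\mathbf p_0^*=\zeta\mathbf q_0$ with $\zeta$ in the fraction field. Then $\zeta J=J$, so $\zeta$ is a unit, because $\cB_0$ is normal.

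By the compatibility of global and local duality, $\mathbf p_0^*(\mathbf b)$ is, up to sign, the local pairing of $\mathbf p_0$ with $e$. This is a unit multiple of $\lambda(\mathbf p_0)$. We conclude that
\begin{equation}\label{Second}
\Fitt_0(\cS_i)=\big(\lambda(\mathbf p_0)^2\big),\qquad \cL_i(\kappa)=a\,\lambda(\mathbf p_0).
\end{equation}

Equations \eqref{First} and \eqref{Second} give the identities of the theorem over $\cB_0$, with $u=a^2$. The quotient ideal $(\ind(\kappa)^2:\Fitt_1(\cS_\bal))$ of the local ring at $\bx_0$ has completion $(a^2)$, again by normality. It is therefore principal, and we take $u$ to be a generator. The identities descend to the local ring by faithful flatness, and extend to a neighbourhood of $\bx_0$ by coherence.

If $\kappa$ does not vanish at $\bx_0$, then $aJ$ is the unit ideal, so $u$ is a unit near $\bx_0$. The assertions about $L_p^{(i)}$ follow from Theorem \ref{Reciprocity}(2). \qed

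\subsection{Proof of Theorem \ref{ThmB} and Corollary \ref{CorC}}

The point $\bx_0$ is $1$-dominant. So the fibre of $\cS_1$ there has dimension $\dim H^1_f(\QQ,V)$, and every element of $\Fitt_0(\cS_1)$ vanishes to at least this order. Theorem \ref{ThmA} gives the inequality.

Suppose now that the central value is non-zero and that the finite root numbers are $+1$. The latter holds if $\gcd(N_1,N_2,N_3)=1$, since one of the three local components is then a principal series at every prime \cite{Prasad}. By Harris--Kudla \cite{HK}, the trilinear period on the automorphic representations of $\GL_2$ generated by the $f_i$ is non-zero. At infinity we may take the vectors appearing in Theorem \ref{Reciprocity}(1), and at primes not dividing $N$ we may take spherical vectors \cite{HK,Prasad}.

At the remaining primes, choose vectors on which the matrices $\operatorname{diag}(x,1)$, for units $x$, act by characters $\chi_i$. Invariance of the period forces $\chi_1\chi_2\chi_3=1$. Translating by a common diagonal matrix, we may assume that the vectors are fixed by the integral upper unipotent matrices. Now twist the $i$-th representation by $\chi_i^{-1}$ and enlarge $N$, keeping it prime to $p$. This changes neither $V$ nor our hypotheses. The three vectors now have level $\Gamma_1(N)$, so they are test vectors by the theory of newforms.

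For these test vectors the period in Theorem \ref{Reciprocity}(1) is non-zero. So is the Euler factor, because $\beta_1\xi_2\xi_3p^{-r-2}$ has absolute value $p^{-1/2}$. Thus $L_p^{(1)}(\bx_0)\neq0$, and $H^1_f(\QQ,V)=0$.

For Corollary \ref{CorC}, the curve $A$ and the representations $\varrho_1,\varrho_2$ are modular \cite{BCDT,KW}, of weights $(2,1,1)$. We have $V\cong V_pA\otimes\varrho$. This is absolutely irreducible, because $V_pA$ remains so on every open subgroup. The form attached to $A$ has a noble stabilisation, since $a_p^2\neq4p$. The remaining hypotheses have been assumed. So $H^1_f(\QQ,V_pA\otimes\varrho)=0$, which is the assertion, as $\varrho$ is self-dual. \qed

\appendix

\section{Justification of hypotheses}\label{App}

\subsection{The three hypotheses}

Let $k_i\geq2$. At least one root of the Hecke polynomial has valuation less than $k_i-1$, so (1) only asks that $\alpha_i\neq\beta_i$. This holds if $v_p(a_p(f_i))\neq(k_i-1)/2$. In particular it holds when $k_i$ is even and $p$ is unramified in the coefficient field. It always holds in weight two, and in general it follows from Tate's conjecture \cite{CE}.

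Hypothesis (2) holds if the $f_i$ have weight at least two, have no complex multiplication, and are pairwise not twists of each other. Indeed, by Goursat's lemma the Zariski closure of the image of Galois then contains $\SL_2^3$. Hypothesis (3) holds for all but finitely many $p$ as soon as some $k_i\geq2$ \cite{Ribet}.

We have not assumed that some Galois element has one-dimensional coinvariants on $V$, as Euler system arguments usually do. No such element exists in $G_{\QQ(\mu_{Np^\infty})}$.

\subsection{An example}

Take eigenforms $f_1,f_2,f_3$ of level one and weights $28,16,12$. The space $S_{28}(\SL_2(\ZZ))$ has dimension two, and $f_2f_3=q^2+\cdots$ is not a multiple of an eigenform. So $\langle f_1,f_2f_3\rangle\neq0$ for both choices of $f_1$, and the central value is non-zero.

The coefficient field of $f_1$ is $\QQ(\sqrt{131\cdot139})$. It contains no $\sqrt p$, so (1) holds for every $p$. For each $p\geq11$, at least one of $f_2,f_3$ is residually irreducible \cite{SD}. Theorem \ref{ThmB} gives $H^1_f(\QQ,V)=0$ for all $p\geq11$. This includes $p=11$ and $p=13$, where neither $f_1$ nor $f_2$ is ordinary.

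\end{document}
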